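\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\ve{\varepsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\DeclareMathOperator{\dist}{dist}

\title{\bf Instability of the semi-major axis\\ in a Kepler problem with time-dependent perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the planar Kepler problem perturbed by a time-periodic force function $\ve U(t,u)$. For a generic smooth $U$ there are intervals, independent of $\ve$, in which the semi-major axis can follow any prescribed path, and this holds for every small $\ve>0$. For a generic tidal perturbation, meaning that the perturbing force vanishes at the centre, such an interval reaches down to zero. There are then solutions that collapse on the centre with energy tending to $-\infty$, and subharmonic solutions whose energy has arbitrarily large oscillations. Solutions are continued through collisions by regularization.
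\end{abstract}

\noindent
{\footnotesize \textbf{AMS-Subject Classification}. 37J40, 37J51, 70F05, 70F16.}

\section{Introduction}

By a classical result of Laplace and Lagrange, the semi-major axis of a slightly perturbed Keplerian orbit has no secular variation at first order. This says nothing about infinite intervals of time. We discuss the long-time question for the system
\begin{equation}\label{eq}
\ddot u=-\frac{u}{|u|^3}+\ve\,\nabla_uU(t,u),\qquad u\in\R^2,
\end{equation}
where $U$ is smooth and $T$-periodic in $t$. As in the work of Boscaggin, Ortega and Zhao \cite{BOZ}, solutions are continued through collisions in such a way that the energy $E=\frac12|\dot u|^2-\frac1{|u|}$ is continuous. When $E<0$ the semi-major axis is $a=-1/(2E)$.

We will prove that $a$ is generically unstable. For a generic $U$ there are intervals $[a_1,la_1]$, with $l$ as large as we wish, in which $a(t)$ can follow any prescribed path, for every small $\ve>0$. More can be said near the centre. Assume that $\nabla_uU(t,0)=0$, as happens when the force is the tide raised by distant bodies on a freely falling centre. Then, generically, the same holds on a whole interval $]0,a_*[$ and for every $\ve\in\,]0,1]$. An arbitrarily weak tide can thus bring a satellite from a fixed distance down to the centre, or lift it from an arbitrarily low orbit.

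The global results known for \eqref{eq} concern mostly periodic solutions. Many generalized $T$-periodic solutions are found in \cite{BOZ} for small $\ve$, and the smallness assumption is removed in \cite{BDP,BOV,Zha23}. For the rectilinear forced problem Ortega \cite{Or} found a dynamics of twist type, and Zhao \cite{Zha16} found invariant tori of arbitrarily negative energy. In one dimension these tori separate the phase space and prevent collapse. In the plane, invariant tori do not separate it, and the question becomes one of Arnold diffusion \cite{Ar}.

Diffusion has been proved for generic perturbations of systems that already have a normally hyperbolic cylinder (see for instance \cite{CY,GT}) and of strictly convex integrable systems \cite{BKZ,KZ}. The recent preprint \cite{Gul} deals with generic autonomous analytic ones. These theorems do not cover the Kepler problem, which is properly degenerate, and in \eqref{eq} we can only perturb by functions of time and position. In Celestial Mechanics there are results on the drift of the eccentricity \cite{FGKR} and of the angular momentum \cite{GPS}. The result closest to ours is due to Clarke, Fejoz and Guardia \cite{CFG}, who obtain large variations of the outer semi-major axis in the four-body problem. They work in a strongly hierarchical regime, where the mean motion of the drifting planet is slower than the secular motion of the inner ones. We are in the ordinary perturbative regime: the range of $a$ is fixed and $\ve\to0$. Here the drift must cross the resonances between the mean motion and the forcing. A resonance creates exponents of order $\sqrt\ve$, while the secular exponents have order $\ve$, so we cannot count on a normally hyperbolic cylinder. Our proof uses none.

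We start from Levi-Civita regularization in the extended phase space, as in \cite{BOZ,Zha16}. The average of a quadratic force function over the Keplerian orbits is a quadratic form on the sphere of orbits. In suitable coordinates it is a pendulum whose convexity always has the same sign as the Keplerian twist. The regularized problem therefore becomes a convex Hamiltonian system on a two-torus, although the motions involved do not minimize the original action.

The solutions are then obtained by minimization. This part adapts the method of Mather \cite{Mat} and Bessi \cite{Bes}, in the form given to it by Bernard \cite{Ber}. It works if the minimizing curves that follow the separatrix of the pendulum do not form large continua.

The main difficulty is to exclude these continua for all values of $a$ and $\ve$ at once. We do so with a random force function that has two scales. The fine scale forces any minimizing curve to approach one of boundedly many others within a polynomial time. This is a quantitative relative of the theorems of Ma\~n\'e \cite{Man} and of Bernard and Contreras \cite{BC} on minimizing measures. After that, a continuum would produce many almost optimal paths between two fixed points, and the coarse scale makes this unlikely. Both estimates use the idea behind the isolation lemma of Mulmuley, Vazirani and Vazirani \cite{MVV}.

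Section \ref{s2} recalls the variational theory that we need, and Section \ref{s3} contains the precise statements. The reduction to a convex system is carried out in Section \ref{s4}. The solutions are constructed in Section \ref{s5}, under a condition which is shown to be generic in Section \ref{s6}. The last section collects some consequences and the cases left open.

\section{Minimizing curves of convex Hamiltonians}\label{s2}

Let $X$ be a flat two-torus and let $H(s,x,P)$, with $x\in X$ and $P\in\R^2$, be a smooth Hamiltonian, periodic in $s$. We assume that $\partial_P^2H$ is positive definite, that $H$ is superlinear in $P$ and that its flow is complete. The Lagrangian is denoted by $L$, and pairs $(x,P)$ are called \emph{states}. An \emph{integer time} $n$ always means $n$ periods. The following facts belong to the theory of Mather, Ma\~n\'e and Fathi; see \cite{Ber,Mat}.

Given $\alpha\in\R$, define the \emph{action} of a curve as $\int(L+\alpha)\,ds$, and let $A^n(x,y)$ be the least action of the curves going from $x$ at time $0$ to $y$ at the integer time $n$. There is exactly one $\alpha$ for which $A^n$ stays bounded as $n\to\infty$, and we always use this value. Set
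$$
\Phi=\inf_{n\ge1}A^n,\qquad h=\liminf_{n\to\infty}A^n .
$$
\begin{itemize}
\item[(W1)] The least action is attained, and minimizers are projections of orbits. If $P$ is the momentum along a minimizer, then $(-P(0),P(n))$ is a superdifferential of $A^n$. The functions $A^n$ are equi-Lipschitz. A closed curve lasting a whole number of periods has non-negative action. Both $\Phi$ and $h$ satisfy the triangle inequality.
\item[(W2)] The Aubry set $\mathcal A=\{x:h(x,x)=0\}$ is compact and non-empty. We have $h(x,y)=\Phi(x,y)$ if $x$ or $y$ lies in $\mathcal A$, and in general
$$
h(x,y)=\min_{o\in\mathcal A}\,[h(x,o)+h(o,y)].
$$
\item[(W3)] A curve $\gamma:\R\to X$ is \emph{semi-static} if its action between any integer times $n<n'$ equals $\Phi(\gamma(n),\gamma(n'))$. The points $\gamma(0)$ of these curves form the Ma\~n\'e set $\mathcal N$, which is compact and contains $\mathcal A$. If $o,o'\in\mathcal A$ and $h(o,x)+h(x,o')=h(o,o')$, then $x\in\mathcal N$.
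\item[(W4)] The numbers $\alpha$ and $A^n$ depend continuously on $H$, and $\mathcal N$ is upper semicontinuous. The Lipschitz constant in (W1) is locally uniform.
\end{itemize}
We use (W4) only for families that are continuous in the $C^2$ topology on compact sets and grow quadratically in $P$, locally uniformly in the parameters.

\section{Main results}\label{s3}

Let $\T=\R/T\Z$. We denote by $\mathcal U$ the space of functions $U\in C^\infty(\T\times\R^2)$, normalized by $U(t,0)=0$, with the topology of uniform convergence of all derivatives on compact sets. Write $f(t)=\nabla_uU(t,0)$, let $\bar f$ be its average, and set
$$
\mathcal U_0=\{U\in\mathcal U:\bar f=0\},\qquad \mathcal U_{\rm tid}=\{U\in\mathcal U: f\equiv0\}.
$$
These three spaces are Fr\'echet spaces. A property is \emph{generic} in one of them if it holds on a residual subset.

\begin{theorem}\label{A}
A generic $U\in\mathcal U$ has the following property. For each $l>1$ there are $a_1,\ve_*>0$ such that $[a_1,la_1]$ is an interval of instability of \eqref{eq} for every $\ve\in\,]0,\ve_*]$.
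\end{theorem}

\begin{theorem}\label{B}
{\rm(i)} For a generic $U\in\mathcal U_{\rm tid}$ there is $a_*>0$ such that $]0,a_*[$ is an interval of instability of \eqref{eq} for every $\ve\in\,]0,1]$.

{\rm(ii)} For a generic $U\in\mathcal U_0$ there are $a_*,C>0$ such that $]C\ve^2,a_*[$ is an interval of instability of \eqref{eq} for every $\ve\in\,]0,1]$ with $C\ve^2<a_*$.
\end{theorem}

Let us explain the terms. Following \cite{BOZ}, a \emph{generalized solution} is a continuous function $u:\R\to\R^2$ with a discrete set of zeros, which solves \eqref{eq} outside this set, and such that $u/|u|$ and $E$ have finite two-sided limits at each zero.

\begin{definition}
An interval $\mathcal I\subset\,]0,\infty[$ is an \emph{interval of instability} if, for every continuous function $\mathfrak a:\R\to\mathcal I$, there are a generalized solution of negative energy and an increasing homeomorphism $\sigma$ of $\R$ such that
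$$
\left|\frac{a(t)}{\mathfrak a(\sigma(t))}-1\right|\le\frac1{100}\qquad\text{for all }t\in\R .
$$
When $\mathfrak a$ is periodic we also require that the solution can be chosen periodic, with period a multiple of $T$.
\end{definition}

In Theorem \ref{B}(i) we may take $\mathfrak a(\sigma)\to0$ as $\sigma\to+\infty$. The solution then satisfies $E(t)\to-\infty$ and $u(t)\to0$.

Both theorems follow from a more explicit one. Assume $T\le1$. Let $Q(t)$ be a smooth $T$-periodic symmetric matrix whose average $\bar Q$ has eigenvalues $\lambda_1,\lambda_2$ such that
\begin{equation}\label{nd}
5\lambda_1,\quad 5\lambda_2,\quad \lambda_1+\lambda_2\quad\text{are distinct,}
\end{equation}
and let $M>\|Q\|_{C^5}$. Given $U\in\mathcal U$, define $G$ by
$$
U(t,u)=f(t)\cdot u+\tfrac12Q(t)u\cdot u+G(t,u).
$$
Identify $\R^2$ with $\mathbb C$. For $c>0$ let $\|G\|_c$ be the $C^2$ norm of the function $(t,z)\mapsto c^{-2}|z|^2G(t,cz^2)$ on $\T\times\{|z|\le2\}$. Given $\delta_*>0$, we call $(c,\ve)\in\,]0,\infty[\,\times\,]0,1]$ \emph{admissible} for $U$ if $\|f\|_{C^5}<M$ and
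\begin{equation}\label{adm}
\mathfrak e:=\sqrt c+\frac{\ve\|f\|_{C^5}}{\sqrt c}+\frac{|\bar f|}{c}+\|G\|_c<\delta_* .
\end{equation}

\begin{theorem}\label{C}
There is $\delta_*>0$, depending only on $\bar Q$ and $M$, with the following property. Let $\mathcal V$ be one of the spaces $\mathcal U,\mathcal U_0,\mathcal U_{\rm tid}$. For a generic $U\in\mathcal V$ and every $\ve\in\,]0,1]$, any interval $\mathcal I$ such that $(c,\ve)$ is admissible for all $c\in\mathcal I$ is an interval of instability.
\end{theorem}

To deduce the first two theorems we use the scaling $u(t)=\beta^2\tilde u(t/\beta^3)$. It replaces $U$ by $\beta^2U(\beta^3t,\beta^2u)$ and $T$ by $T/\beta^3$, and it divides semi-major axes by $\beta^2$.

\begin{proof}[Proof of Theorem \ref{B}]
By scaling we can assume $T\le1$. Let $\mathcal V$ be $\mathcal U_0$ or $\mathcal U_{\rm tid}$. The functions $U_0\in\mathcal V$ for which $Q=D_u^2U_0(\cdot,0)$ satisfies \eqref{nd} form an open dense set. Fix one of them, and take $M$ large. For $U$ near $U_0$ and $c\le1$, Taylor's formula gives
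$$
\|G\|_c\le C\big(\|D_u^2U(\cdot,0)-Q\|_{C^2}+c\big).
$$
Hence there are a neighbourhood of $U_0$ and $a_*>0$ such that $(c,\ve)$ is admissible whenever $(4\ve\|f\|_{C^5}/\delta_*)^2<c<a_*$. Countably many such neighbourhoods cover the open dense set, and Theorem \ref{C} applies in each.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We can fix an integer $l$. It suffices to find, inside any non-empty open subset of $\mathcal U$, a non-empty open set in which the property is generic. Take $Q={\rm diag}(2,-1)$, a corresponding $M$, and $c_1>0$ with $\sqrt{lc_1}<\delta_*/2$. The given open set contains all the functions
$$
U=\psi U_1+\tfrac N2(1-\psi)\,Qu\cdot u,\qquad N>0,
$$
for some $U_1\in\mathcal U$ and some compactly supported $\psi(u)$ equal to $1$ on a large disc. After scaling, \eqref{eq} becomes the equation with parameter $\ve N\beta^6$ and force function
\begin{align*}
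\tilde U&=N^{-1}\beta^{-4}U(\beta^3t,\beta^2u)\\
&=\tfrac12Qu\cdot u-\tfrac12\psi(\beta^2u)\,Qu\cdot u+N^{-1}\beta^{-4}(\psi U_1)(\beta^3t,\beta^2u).
\end{align*}
For $c\in[c_1,lc_1]$, the second term contributes to $c^{-2}|z|^2G(t,cz^2)$ the function $(\beta\sqrt c)^{-6}g(\beta\sqrt c\,z)$, with $g$ fixed and compactly supported. Its $C^2$ norm is $O(\beta^{-4})$. For fixed $\beta$ the third term contributes $O(1/N)$ to $\mathfrak e$. Recall that $\delta_*$ does not depend on the period $T/\beta^3\le1$. Choosing $\beta$ and then $N$ large, all of $[c_1,lc_1]\times\,]0,1]$ is admissible for $\tilde U$, and also for nearby functions. Theorem \ref{C} gives the result with $a_1=\beta^2c_1$ and $\ve_*=N^{-1}\beta^{-6}$.
\end{proof}

\section{Reduction to a convex Hamiltonian}\label{s4}

We now begin the proof of Theorem \ref{C}. After a rotation, $\bar Q$ is diagonal. In this section and the next, constants denoted by $C$ depend only on $\bar Q$ and $M$.

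\subsection{The regularized system}

With $u=z^2$ and $\dot u=w/(2\bar z)$, the regularized Hamiltonian is
$$
\mathcal K=\tau|z|^2+\tfrac18|w|^2-1-\ve|z|^2U(t,z^2),
$$
with Liouville form $w\cdot dz+\tau\,dt$. An orbit in $\{\mathcal K=0\}$ along which $t$ runs through $\R$ gives a generalized solution, with $E=-\tau+\ve U$. This is shown in the proof of \cite[Lemma 4.1]{BOZ}, which uses periodicity only to know that $t$ runs through $\R$.

For $\tau>0$ we make the canonical change
$$
z=(8\tau)^{-1/4}Z,\qquad w=(8\tau)^{1/4}Y,\qquad t=\theta-\frac{Z\cdot Y}{4\tau},
$$
with $Z,Y\in\R^2$ and $\theta\in\T$. Given a unitary basis $v_1,v_2$ of $\mathbb C^2$, write
$$
\zeta=Z-iY=\sqrt{2J_1}\,e^{i(\phi+q/2)}v_1+\sqrt{2J_2}\,e^{i(\phi-q/2)}v_2,
$$
and put $J=J_1+J_2$ and $\Gamma=\frac12(J_2-J_1)$. Modulo the symmetry $(z,w)\mapsto(-z,-w)$, the angles $\phi\in\R/\pi\Z$ and $q\in\R/2\pi\Z$ are independent. Up to a closed form, the opposite of the Liouville form is $-\tau\,d\theta+\Gamma\,dq-J\,d\phi$. With $\hat a=1/(2\tau)$, the equation $\mathcal K=0$ reads
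\begin{equation}\label{J}
J=2\sqrt{\hat a}\,\big(1+\ve|u|\,U(t,u)\big).
\end{equation}
Where it can be solved as $J=\mathcal J(\phi,\theta,q,\tau,\Gamma)$, the orbits are those of the Hamiltonian $\mathcal J$, with time $\phi$, positions $(\theta,q)$ and momenta $(-\tau,\Gamma)$. The period $\pi$ corresponds to one revolution. Notice that $2\sqrt{\hat a}$ is a convex function of $-\tau$.

A Keplerian orbit with $a=1$ is determined by its eccentricity vector $e$ and its angular momentum $j$, which satisfy $e_1^2+e_2^2+j^2=1$. Up to signs, $(e_1,e_2,j)$ is the Hopf image
$$
|\zeta|^{-2}\big(|\zeta_1|^2-|\zeta_2|^2,\ 2\,{\rm Re}\,\zeta_1\bar\zeta_2,\ 2\,{\rm Im}\,\zeta_1\bar\zeta_2\big).
$$
The time averages of the squares of the coordinates along and across $e$ are $\frac12(1+4|e|^2)$ and $\frac12(1-|e|^2)$. Hence the time average of $\frac12\bar Qu\cdot u$ is
\begin{equation}\label{avg}
\tfrac14\big[5\lambda_1e_1^2+5\lambda_2e_2^2+(\lambda_1+\lambda_2)j^2\big].
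\end{equation}
Let $\omega_1<\omega_2<\omega_3$ be the numbers \eqref{nd}, and let $p=2\Gamma/J$. Unitary changes of basis induce all the rotations of the sphere. We can therefore choose $v_1,v_2$ so that the variables multiplying $\omega_2,\omega_1,\omega_3$ in \eqref{avg} are, up to signs,
$$
\sqrt{1-p^2}\cos q,\qquad \sqrt{1-p^2}\sin q,\qquad p .
$$
Twice \eqref{avg} then equals $\frac12\omega_2+F(q,p)$, where
$$
F=\tfrac12m(q)p^2+V(q),\quad m=\omega_3-\omega_2+(\omega_2-\omega_1)\sin^2q,\quad V=-\tfrac12(\omega_2-\omega_1)\sin^2q .
$$
This is a pendulum with $m>0$ and saddles at $q\in\pi\Z$, $p=0$. On $\{F\le0\}$ we have $p^2\le(\omega_2-\omega_1)/(\omega_3-\omega_1)<1$. Fix $p_*<1$ such that $|p|<p_*$ on this set.

We denote by $\hat u(\phi,q,p)$ the point of phase $\phi$ on the Keplerian orbit with $a=1$ and elements $(q,p)$. It is smooth for $|p|<1$, also at collisions, and $2\phi$ is the eccentric anomaly up to a constant.

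\subsection{Minimizers of the model}

From now on $X=\T\times(\R/20\pi\Z)$, a finite covering of the configuration torus, with $x=(\theta,q)$ and $P=(I,p)$. A \emph{$\delta$-model} is a Hamiltonian
$$
H=K(I)+F(q,p)+R(s,x,P)
$$
with the following properties. We have $K(0)=0$, and $K''$ is bounded with $K''\ge1$. The function $R$ has period $\mathsf T\le\delta$ in $s$ and period $2\pi$ in $q$, it has compact support in $P$, and it vanishes for $|p|\ge1$. Finally, $R$ and its first and second derivatives in $(x,P)$ are bounded by $\delta$. For small $\delta$ the theory of Section \ref{s2} applies.

Let $d$ be the distance on $\R/20\pi\Z$ defined by $\sqrt{-2V/m}\,|dq|$, and let $\tilde d$ be the corresponding distance on $\R$. We apply them to points of $X$, or of $\T\times\R$, through the coordinate $q$. Set $\Sigma_\rho=\{\dist(q,\pi\Z)\le\rho\}$. Its components are called \emph{strips}.

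\begin{lemma}\label{model}
There is $C_0$, depending only on $F$, such that for each small $\rho>0$ there are $\delta>0$ and $S\ge2$ for which every $\delta$-model satisfies the following.
\begin{itemize}
\item[(a)] Any curve from $x$ to $y$ has action at least $(1-\rho^4)\tilde d-\rho^4$, where $\tilde d$ is the distance between the ends of its lift to $\T\times\R$. In particular the action is at least $d(x,y)-\rho^3$.
\item[(b)] $\Phi(x,y)\le d(x,k\pi)+d(k\pi,y)+\rho^3$ for every $k\in\Z$.
\item[(c)] A curve between integer times which is outside $\Sigma_\rho$ at some instant of each of $k\ge1$ periods has action at least $k\rho^2\mathsf T/C$. In particular $\mathcal A\subset\Sigma_\rho$.
\item[(d)] Let $(\gamma,P)$ be an orbit with $|p|\le1$ on $[s_0-1,s_0]$, and let $y\in\R^2$, $|y|\le3$. On this interval, the action of $\gamma(s)+(s-s_0+1)y$ exceeds that of $\gamma$ by at most $P(s_0)\cdot y+C_0|y|^2$. The same holds on $[s_0,s_0+1]$ with $(s_0+1-s)y$ and $-P(s_0)\cdot y$.
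\item[(e)] If $n\mathsf T\ge S$, the minimizers of $A^n$ satisfy $F\le\rho^2$ and $|I|\le C_0$.
\end{itemize}
\end{lemma}

\begin{proof}
For $R=0$ we have $\alpha=0$, and the Lagrangian is
$$
L_0=K^*(\dot\theta)+\frac{\dot q^2}{2m}-V,\qquad 0\le K^*(v)\le\tfrac12(v-K'(0))^2 .
$$
In general $|L-L_0|\le\delta$. Thus $|\alpha|\le\delta$ and $|L+\alpha-L_0|\le2\delta$.

Let $r\ll\rho^4$. There is $S_1=S_1(r)$ such that, on any time interval of length between $S_1$ and $S_1+1$, we can join $x$ to $y$ with action at most $d(x,k\pi)+d(k\pi,y)+r$. Indeed, let $q$ follow the separatrices, cross small neighbourhoods of the saddles in a finite time, and rest at $k\pi$. Let $\theta$ have a constant velocity within $1/S_1$ of $K'(0)$, which is possible since $T\le1$. Then take $\delta S_1\ll r$. This proves (b). It also shows that a curve with both ends in one strip of $\Sigma_r$ can be closed up at a cost at most $2r$. By (W1), such a curve has action at least $-2r$.

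To prove (a), lift the curve. Remove the part between its first and last visits to the first strip of $\Sigma_r$ that it meets, and repeat with the rest of the curve. We remove $k$ parts, attached to distinct strips. The remaining parts lie outside the strips, where for small $\delta$
$$
L+\alpha\ge(1-r)\sqrt{-2V/m}\,|\dot q| .
$$
Their total length $\ell$ satisfies $\ell\ge\tilde d-Ckr^2$ and $k\le1+C\ell$. The action is therefore at least $(1-r)\ell-2rk\ge(1-Cr)\tilde d-Cr$.

Outside $\Sigma_{\rho/2}$ we have $L+\alpha\ge(\dot q^2+\rho^2)/C$. This proves (c) for curves that do not meet $\Sigma_{\rho/2}$. For the others, consider the maximal time intervals spent outside $\Sigma_{\rho/2}$ during which the curve leaves $\Sigma_\rho$. Such an interval, of length $\ell$, contributes at least $\rho^2(1+\ell)/C$ and meets at most $2+\ell/\mathsf T$ periods. Each complementary interval contributes at least $-\rho^3$ by (a). Summing, we get (c).

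The second derivatives of $L$ are $H_{PP}^{-1}$, $-H_{PP}^{-1}H_{Px}$ and $-H_{xx}+H_{xP}H_{PP}^{-1}H_{Px}$. Where $\dot q$ is bounded, they are bounded in terms of $F$ alone. Taylor's formula gives (d).

A semi-static curve has action at most $\max\Phi\le C$ between integer times. Joining $x$ and $y$ to it, we see that $A^n(x,y)\le C$ if $n\mathsf T\ge2S_1+3$. By (a), the lift of $q$ along a minimizer then varies by at most $C$. On the other hand $|\dot F|\le C\delta$ and $\dot q=mp+O(\delta)$ along orbits. Suppose that $F>\rho^2$ at some time, and that $\delta S\ll\rho^2$. Then $F\ge\rho^2/2$ on an interval of length $S/2$, where $\dot q$ has a constant sign and $|\dot q|\ge\rho/C$. This is impossible if $S\gg1/\rho$. Hence $F\le\rho^2$, and $|p|\le p_*$. Finally, (d) with $y=(\pm T,0)$ does not change the ends of the curve in $X$. Minimality gives $|I|\le C_0T\le C_0$.
\end{proof}

States and orbits with $F\le\rho^2$ and $|I|\le C_0$ will be called \emph{tame}. Semi-static curves are tame by (e). We write $\Sigma=\Sigma_\rho$.

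\subsection{The normal form}

Put $u_0=\hat a\,\hat u(\phi,q,\Gamma/\sqrt{\hat a})$ and
$$
\mathcal J_1=2\sqrt{\hat a}\,|u_0|\big(f(\theta)\cdot u_0+\tfrac12Q(\theta)u_0\cdot u_0\big)=\bar{\mathcal J}_1+\partial_\theta g_1+\partial_\phi g_2 .
$$
Here $\bar{\mathcal J}_1$ is the average in $(\phi,\theta)$, the function $g_1$ is independent of $\phi$ and has zero average in $\theta$, and $g_2$ has zero average in $\phi$. We make the canonical change given, for each $\phi$, by the time-one map of
$$
\chi=\ve\big(g_2+\tfrac12\hat a^{-3/2}g_1\big),
$$
and we keep the same names for the new variables. This change depends on $U$ only through $f$.

Given $c>0$ we set $\nu=c^{3/2}$ and $\kappa=\ve c^3$, and we define $I$, $p$ and $s$ by
\begin{equation}\label{scal}
-\tau=-\frac1{2c}+\sqrt c\,I,\qquad \Gamma=\sqrt c\,p,\qquad s=\kappa\phi .
\end{equation}
The point $(t,u)$ corresponding to a phase $\phi$ and a state $(x,P)$ is called its \emph{position}. The set of positions along an orbit is its \emph{trace}.

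\begin{proposition}\label{nf}
Let $\delta_*$ be small and let $(c,\ve)$ be admissible. In a fixed neighbourhood of $\{|I|\le C_0,\ |p|\le p_*\}$ the regularized system is given by a $C\delta_*$-model $H$, which depends smoothly on $(c,\ve)$ and continuously on $U$. In this neighbourhood
\begin{equation}\label{pos}
(t,u/c)=\big(\theta,\hat u(\phi,q,p)\big)+O(\sqrt c)\quad\text{in }C^1,\qquad a/c=1+O(\nu),
\end{equation}
and $d\theta/d\phi=2\nu+O(\nu^2)$, while the other velocities are $O(\nu^2)$. The derivative of $H$ with respect to $U$, in a direction $W$ vanishing near $u=0$, is $W(t,u)$ times a function which is positive for $u\ne0$.
\end{proposition}

\begin{proof}
We estimate in the variables $(\theta,q,I,p)$, on a fixed set where $I$ is bounded and $|p|$ stays away from $1$. Hamiltonians are divided by $\sqrt c$, as \eqref{scal} requires. Let $\Omega=c^2\|f\|_{C^5}+c^3$. The unperturbed part becomes $K_0=2(1-2\nu I)^{-1/2}$. In $C^5$ we have $\ve\mathcal J_1=O(\ve\Omega)$ and $\chi=O(\ve\Omega/\nu)=O(\sqrt c)$.

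The implicit function theorem solves \eqref{J}, with $\partial_J\mathcal K>0$, and gives in $C^2$
$$
\mathcal J=K_0+\ve\mathcal J_1+O\big(\ve\Omega\nu+\ve^2\Omega^2+\kappa\|G\|_c\big).
$$
The three errors come from replacing $t$ by $\theta$, from replacing $J$ by $2\sqrt{\hat a}$, and from $G$. At first order, the change generated by $\chi$ adds
$$
-\partial_\phi\chi-2\hat a^{3/2}\partial_\theta\chi=-\ve(\mathcal J_1-\bar{\mathcal J}_1)+O(\ve\Omega\nu).
$$
Its second order terms are $O(\ve^2\Omega^2/\nu)$ in $C^2$. An average in $\phi$ with weight $|\hat u|$ is a time average, so \eqref{avg} yields
$$
\ve\bar{\mathcal J}_1=\kappa\big(\tfrac12\omega_2+F+O(\nu+|\bar f|/c)\big).
$$
After division by $\kappa$ all the errors are $O(\mathfrak e)$. Up to a constant we obtain $K+F+R$, with $K=(K_0-2)/\kappa$ and $K''=6\ve^{-1}(1-2\nu I)^{-5/2}\ge1$. We multiply $R$ by a fixed cut-off function of $P$. We extend $K$ by replacing $I$, in the formula for $K''$, with a fixed bounded function equal to $I$ on the relevant interval. The period is $\pi\kappa$.

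The estimates on positions and velocities follow from the same bounds and from $Z\cdot Y/\tau=O(\nu)$. The estimate on $a$ follows from $E=-\tau+\ve U$ and $|U|\le Cc$. Finally, $W$ does not affect $\chi$, and the derivative of $\mathcal J$ in the direction $W$ is $\ve|u|\,W(t,u)/\partial_J\mathcal K$.
\end{proof}

\subsection{Recovering states from positions}

Our perturbations depend on positions only, so we need to know how far positions determine states. Let $\mathcal O\subset\R^2$ be the union of the origin and the two Keplerian orbits $\hat u(\cdot,q_0,0)$, with $q_0=0,\pi$. Put $C_1=6C_0+3$ and
$$
B=\{x\in X:|q-\pi/2|\le\pi/4\}.
$$

\begin{lemma}\label{obs}
There is $r_0>0$ such that the following holds if $\rho$ and then $\delta_*$ are small. To each strip we can attach a point $\bar u$, with $|\bar u|\ge3r_0$, and at most two intervals of phases contained in $]0,\pi[$, so that:
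\begin{itemize}
\item[(a)] Tame states over $\Sigma$ satisfy $\dist(u/c,\mathcal O)\le r_0$. A tame orbit starting in $B$ reaches a point with $\dist(u/c,\mathcal O)\ge3r_0$ during its first period.
\item[(b)] In each period spent in the strip, a tame orbit reaches a point with $|u/c-\bar u|\le r_0/2$. Whenever $|u/c-\bar u|\le2r_0$, its phase lies in one of the intervals.
\item[(c)] Consider two tame orbits spending a period in the strip, and phases $\phi,\phi'$ in the same interval. Let $\Delta_*$ be the difference between the values of $(t,u/c)$ for the first orbit at $\phi$ and for the second at $\phi'$. If their states at the common phase $\phi$ satisfy $|P-P'|\le C_1(|x-x'|+\epsilon)$, then $|x-x'|\le C(|\Delta_*|+\epsilon)$.
\end{itemize}
\end{lemma}

\begin{proof}
We claim that the orbit $\hat u(\cdot,q_0,0)$ contains a point $\bar u\ne0$, reached at one or two phases, at each of which
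\begin{equation}\label{wedge}
\hat u_\phi\wedge\hat u_q\ne0,\qquad |\hat u_\phi\wedge\hat u_p|\le\frac1{2C_1}|\hat u_\phi\wedge\hat u_q| .
\end{equation}
These products measure displacements normal to the orbit. In the space of $(e_1,e_2,j)$ the saddle lies on a coordinate axis, and $\partial_q,\partial_p$ point along the other two.

If the saddle is on the $j$ axis, the orbit is the unit circle. From $|u|+e\cdot u=1-|e|^2$, the normal displacement at $\bar u$ is $-e\cdot\bar u$ to first order. We take for $\bar u$ the direction of $e$ that corresponds to $\partial_q$.

Otherwise the orbit is rectilinear. In terms of the eccentric anomaly $\vartheta$, the nearby orbits are
$$
(\cos\vartheta-|e|)\frac e{|e|}+j\sin\vartheta\,\frac{e^\perp}{|e|}.
$$
The two normal displacements have sizes $1-\cos\vartheta$ and $|\sin\vartheta|$. Their ratio takes every positive value for $0<\vartheta<\pi$, and it is the same at the two passages $\pm\vartheta$ through a point. The claim follows.

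Multiplying $v_1,v_2$ by a common unit factor, we can assume that none of these phases is $0$ modulo $\pi$. We choose short intervals around them. A Keplerian orbit with $|q-\pi/2|\le\pi/4$ is not contained in $\mathcal O$, and tame states over $\Sigma$ have $|p|\le C\rho$. Hence (a) and (b) follow from \eqref{pos} by compactness, choosing $r_0$, $\rho$ and $\delta_*$ in this order.

For (c), lift $\theta$ to $\R$ so that the difference of the values of $t$ is their distance in $\T$. Let $\Delta$ be the difference of the two points in the variables $(\phi,x,P)$. Denote by $o(1)$ quantities that are small with the intervals, $\rho$ and $\delta_*$. By \eqref{pos}, \eqref{wedge} and the mean value theorem,
\begin{align*}
|\Delta\theta|&\le|\Delta_*|+o(1)|\Delta|,\\
|\Delta q|&\le\tfrac1{2C_1}|\Delta p|+C|\Delta_*|+o(1)|\Delta|,\\
|\Delta\phi|&\le C(|\Delta q|+|\Delta p|+|\Delta_*|)+o(1)|\Delta| .
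\end{align*}
States move with velocity $O(\nu)$ in the time $\phi$, so the hypothesis gives
$$
|\Delta P|\le C_1(|\Delta\theta|+|\Delta q|+\epsilon)+o(1)|\Delta| .
$$
The four inequalities imply $|\Delta|\le C(|\Delta_*|+\epsilon)$, and (c) follows.
\end{proof}

We now fix $\rho$, small enough for the lemmas above and for the comparisons of the next section, and then we fix $\delta_*$. They depend only on $\bar Q$ and $M$.

\section{Construction of the solutions}\label{s5}

For an admissible pair $(c,\ve)$ consider the following condition on the model.
\begin{itemize}
\item[(G)] Every connected subset of $\mathcal N\cap B$ has diameter less than $T/10$.
\end{itemize}

\begin{proposition}\label{drift}
Fix $U$ and $\ve$. If $(c,\ve)$ is admissible and satisfies {\rm(G)} for all $c\in\mathcal I$, then $\mathcal I$ is an interval of instability.
\end{proposition}

\begin{proof}
Subscripts will indicate the value of $c$.

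\emph{Step 1: local data.} Fix $b\in\mathcal I$ and let $B'=\{|q-\pi/2|\le\pi/8\}$. By (G), the compact set $\mathcal N_b\cap B$ is a finite disjoint union of compact sets of diameter less than $T/10$. Those that meet $B'$ lie in the interior of $B$. A small neighbourhood of their union is an open set $D_b$ such that
$$
\mathcal N_b\cap B'\subset D_b,\qquad \overline D_b\subset B,\qquad \partial D_b\cap\mathcal N_b=\emptyset,
$$
and such that $\theta$ has a smooth real lift $\tilde\theta$ near $\overline D_b$. By (W3) and compactness there is $\Delta_b>0$ with
\begin{equation}\label{gap}
h_b(o,x)+h_b(x,o')\ge h_b(o,o')+\Delta_b\qquad(x\in\partial D_b,\ o,o'\in\mathcal A_b).
\end{equation}
Let $\eta_b=\min(\rho^3,\Delta_b/7)$. Since the $A^n_b$ are equi-Lipschitz, there are integers $N\le N'$, with $N\mathsf T>S$, such that
$$
G_{b,c}=\min_{N\le n\le N'}A_c^n
$$
is uniformly within $\eta_b/2$ of $h_b$ for $c=b$. By (W4), $b$ has a neighbourhood $V_b$ in $\mathcal I$ such that, for $c,c'\in V_b$, we still have $N\mathsf T>S$, and also $|c/c'-1|<10^{-3}$ and
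\begin{equation}\label{near}
|G_{b,c}-h_b|<\eta_b,\qquad \big|\sqrt{c/b}\,G_{b,c}-h_b\big|<\eta_b,\qquad \Big|\frac1c-\frac1{c'}\Big|\max_{\overline D_b}|\tilde\theta|<\sqrt b\,\eta_b .
\end{equation}

\emph{Step 2: the functional.} Given $\mathfrak a$, choose an increasing sequence $(\sigma_k)_{k\in\Z}$, unbounded in both directions, and points $b_k$ with $\mathfrak a([\sigma_k,\sigma_{k+1}])\subset V_{b_k}$. Put $c_k=\mathfrak a(\sigma_k)$ and $q_k=\pi/2+4k\pi$. Let $D^k$ be the translate of $D_{b_k}$ by $4k\pi$ in $q$, with the translated lift $\tilde\theta$. For $x_k\in\overline{D^k}$ and $y_k\in X$ consider the formal sum
$$
\sum_k\Big[\sqrt{c_k}\,G_{b_k,c_k}(y_k,x_k)+\Big(\frac1{2c_{k+1}}-\frac1{2c_k}\Big)\tilde\theta(x_k)+\sqrt{c_{k+1}}\,G_{b_k,c_{k+1}}(x_k,y_{k+1})\Big].
$$
Minimizing finite parts of the sum and passing to a limit, we find a sequence in which each variable minimizes the sum of the two or three terms containing it. If $\mathfrak a$ is periodic, we take $(b_k,c_k)$ periodic, with period a multiple of $5$, and minimize over periodic sequences.

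\emph{Step 3: $x_k\notin\partial D^k$.} Write $h=h_{b_k}$. By (W2) there are $o^\pm\in\mathcal A_{b_k}$ with
$$
h(y_k,x_k)=h(y_k,o^-)+h(o^-,x_k),\qquad h(x_k,y_{k+1})=h(x_k,o^+)+h(o^+,y_{k+1}).
$$
We first locate $o^+$. Compare $y_{k+1}$ with a point $y$ having $q=q_k+2\pi$. Aubry sets lie in $\Sigma$ and are $2\pi$-periodic in $q$. So $\mathcal A_{b_k}$ has a point between $x_k$ and $y$, and $\mathcal A_{b_{k+1}}$ has one between $y$ and $x_{k+1}$. By (W2), Lemma \ref{model}(b) and \eqref{near},
$$
h(x_k,y_{k+1})+h_{b_{k+1}}(y_{k+1},x_{k+1})\le d(x_k,x_{k+1})+C\rho^2 .
$$
Lemma \ref{model}(a) then gives $d(x_k,o^+)+d(o^+,x_{k+1})\le d(x_k,x_{k+1})+C\rho^2$. Since $o^+\in\Sigma$ is far from both $x_k$ and $x_{k+1}$, its coordinate $q$ must lie in $]q_k,q_k+4\pi[$. In the same way, that of $o^-$ lies in $]q_k-4\pi,q_k[$.

Thus $h(o^-,o^+)\le8d(0,\pi)+C\rho^2$. Along a curve from $o^-$ to $o^+$ that avoids $\{q=q_k\}$, the lift of $q$ changes by at least $12\pi$. By Lemma \ref{model}(a), the minimizers of $A^n(o^-,o^+)$ along a sequence realizing $h$ must cross $\{q=q_k\}$. They are tame and the period is small, so at some integer time they lie in the translate of $B'$. A limit $x^*$ of these points satisfies $\Phi(o^-,x^*)+\Phi(x^*,o^+)\le h(o^-,o^+)$. By (W2) and (W3), equality holds with $h$ in place of $\Phi$, and $x^*\in D^k$.

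If $x_k$ were on $\partial D^k$, then \eqref{gap} and the triangle inequality would give
$$
h(y_k,x_k)+h(x_k,y_{k+1})\ge h(y_k,x^*)+h(x^*,y_{k+1})+\Delta_{b_k}.
$$
By \eqref{near}, replacing $x_k$ with $x^*$ would lower the sum by at least $\sqrt{b_k}\,(\Delta_{b_k}-6\eta_{b_k})>0$, a contradiction.

\emph{Step 4: the solution.} Each term $G$ is realized by a minimizer of duration at least $S$. This is a tame orbit, and hence an orbit of the regularized system. All the variables are interior minima, so the superdifferentials in (W1) vanish. At $y_k$ the incoming and outgoing momenta agree. At $x_k$ they satisfy
$$
\sqrt{c_k}\,P^--\Big(\frac1{2c_k},0\Big)=\sqrt{c_{k+1}}\,P^+-\Big(\frac1{2c_{k+1}},0\Big).
$$
By \eqref{scal} this says that $(-\tau,\Gamma)$ is continuous. The variables $(\theta,q,\tau,\Gamma)$ do not depend on $c$, so the pieces form one orbit in $\{\mathcal K=0\}$.

On each piece $\theta$ increases by at least $S\nu/\kappa\ge2/\nu$. Hence $t$ runs through $\R$, and we have a generalized solution. Let $t_k$ be the time of the passage through $x_k$. On $[t_{k-1},t_k]$ we have $a/c_k=1+O(\delta_*^3)$ by \eqref{pos}. The piecewise affine map $\sigma$ with $\sigma(t_k)=\sigma_k$ therefore has the required property. In the periodic case we choose the pieces periodically and obtain a closed orbit, which gives a solution with period a multiple of $T$.
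\end{proof}

\section{Genericity of condition (G)}\label{s6}

Let $\Lambda\subset\,]0,\infty[\,\times\,]0,1]$ be a compact rectangle. Denote by $\mathcal V_\Lambda$ the open set of those $U\in\mathcal V$ for which every $\lambda=(c,\ve)\in\Lambda$ is admissible.

\begin{proposition}\label{gen}
The functions that satisfy {\rm(G)} for all $\lambda\in\Lambda$ form an open dense subset of $\mathcal V_\Lambda$.
\end{proposition}

Theorem \ref{C} follows from Propositions \ref{drift} and \ref{gen}. Indeed, we remove from $\mathcal V$ one nowhere dense set for each rectangle with rational vertices, and every admissible pair lies in such a rectangle made of admissible pairs.

Openness follows from (W4), since a Hausdorff limit of continua of diameter at least $T/10$ is again such a continuum. To prove density we fix $U\in\mathcal V_\Lambda$ and an integer $r\ge7$. We look for a smooth $W$, arbitrarily small in $C^r$ and vanishing near $u=0$, such that $U+W$ satisfies (G) on $\Lambda$. Notice that $U+W$ remains in $\mathcal V_\Lambda$.

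In this section the period of the model is the unit of time. The perturbation will have two scales $\mu\ll\mu_0$. Constants $C$ may now depend on $U$, $\Lambda$, $r$ and $\mu_0$, but never on $\mu$.

\subsection{Random perturbations}

Let $[c_-,c_+]$ be the range of $c$ in $\Lambda$. For $\mu_*\in\{\mu_0,\mu\}$ choose a maximal $\mu_*$-separated subset of $\T\times\{r_0c_-\le|u|\le3c_+\}$. Its points are the \emph{cells} of scale $\mu_*$, and their number is $O(\mu_*^{-3})$. To a cell $j$ we attach a bump function $\psi_j\ge0$ which equals $1$ within distance $2\mu_*$ of $j$, vanishes beyond distance $3\mu_*$, and has derivatives of order $k$ of size $O(\mu_*^{-k})$. Put
$$
\beta=3r+22,\qquad \eta=\mu^\beta,\qquad W=\sum_j\xi_j\psi_j ,
$$
where the sum runs over the cells of both scales. The coefficients are independent, and $\xi_j$ is uniformly distributed among the multiples of $\eta$ in $[0,\mu_*^{r+1}]$. Then $\|W\|_{C^r}=O(\mu_0)$. We will show that, for each small $\mu_0$, condition (G) holds on $\Lambda$ with probability tending to $1$ as $\mu\to0$.

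An orbit \emph{avoids} a cell if its position stays at distance at least $4\mu_*$ from it. It \emph{occupies} the cell while its position is within $3\mu_*/2$ of it. We write $\mathsf S_{\lambda,\xi}(\gamma)=\int_\gamma L$ for the action without the term $\alpha$. For a curve of bounded velocity and duration $n$,
\begin{equation}\label{lip}
|\mathsf S_{\lambda',\xi}(\gamma)-\mathsf S_{\lambda,\xi}(\gamma)|\le Cn|\lambda'-\lambda| .
\end{equation}

\begin{lemma}\label{comp}
Let $\xi,\xi'$ differ only at some cells $j_1,\dots,j_\ell$ of the same scale, and let $\gamma$ be a tame orbit segment for $(\lambda,\xi)$. If $\gamma$ avoids all these cells, then $\mathsf S_{\lambda,\xi'}(\gamma)=\mathsf S_{\lambda,\xi}(\gamma)$. If it avoids all of them except $j_i$, which it occupies for a time $\vartheta$, and if $\xi'_{j_i}\ge\xi_{j_i}$, then
$$
\mathsf S_{\lambda,\xi'}(\gamma)\le\mathsf S_{\lambda,\xi}(\gamma)-\vartheta\,(\xi'_{j_i}-\xi_{j_i})/C .
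$$
\end{lemma}

\begin{proof}
Move from $\xi$ to $\xi'$ along a segment, keeping the curve in $X$ fixed. The derivative of $L$ is minus the derivative of $H$, evaluated at the momentum dual to $\dot\gamma$. The Hamiltonian changes by $O(\mu_*^r)$ in $C^1$, with a constant independent of both scales. Hence this momentum and the corresponding position change by $O(\mu_*^r)$, which is less than $\mu_*/2$. The last statement of Proposition \ref{nf} gives the result.
\end{proof}

The next lemma is our version of the isolation argument.

\begin{lemma}\label{iso}
Let $j_1,\dots,j_\ell$ be distinct cells of scale $\mu_*$, let $\mathcal Z$ be a set of coefficient vectors, and let $v:\mathcal Z\to\R$. Let $\epsilon,\vartheta>0$ with $\epsilon/\vartheta\ge\eta$. Assume that, whenever $\xi,\xi'\in\mathcal Z$ agree outside these cells,
$$
v(\xi')\le v(\xi)+\epsilon-\vartheta\max\{0,\ \xi'_{j_1}-\xi_{j_1},\dots,\xi'_{j_\ell}-\xi_{j_\ell}\}.
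$$
Then $\mathcal Z$ has probability at most $\big(3\epsilon/(\vartheta\mu_*^{r+1})\big)^\ell$.
\end{lemma}

\begin{proof}
Add the inequality to the one with $\xi$ and $\xi'$ exchanged. We get $|\xi'_{j_i}-\xi_{j_i}|\le2\epsilon/\vartheta$ for each $i$. Now condition on the remaining coefficients.
\end{proof}

We will also use an elementary fact, a case of Tur\'an's theorem. In a finite directed graph with at most $k$ edges leaving each vertex, one can select a proportion at least $1/(2k+1)$ of the vertices with no edges among them.

\subsection{The fine scale}

A \emph{loop} is the restriction of a semi-static curve to an interval $[n_1,n_2]$, with integers $n_1<n_2$, such that the states at the two ends are within distance $\eta$. Tame states form a compact set of dimension four. Hence a semi-static curve contains a loop in every time interval of length $C\eta^{-4}$.

A loop has action at most $C\eta$. Indeed, the action on $[n_1-1,n_2]$ is at most $A^1(\gamma(n_1-1),\gamma(n_2))$, which exceeds the action on $[n_1-1,n_1]$ by at most $C\eta$. By Lemma \ref{model}(c), each loop lies in one strip. We call two loops \emph{close} if they have points, taken at integer times, within distance $\sqrt\mu$ in $X$.

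\begin{lemma}\label{graph}
The states of two loops at any common phase satisfy
$$
|P-P'|\le C_1\big(|x-x'|+C\sqrt\eta\big).
$$
\end{lemma}

\begin{proof}
Fix $x_0\in X$. Let $v(s,x)$ be the infimum of the actions of the curves that start from $x_0$ at an integer time not later than $s-1$ and reach $x$ at time $s$. This function is periodic in $s$, and $v(0,\cdot)=\Phi(x_0,\cdot)$ is Lipschitz. The \emph{defect} of a curve, that is, its action minus the increment of $v$ along it, is non-negative and additive. A loop has defect at most $C\eta$.

The same bound holds on the shifted intervals $[n_1+i,n_2+i]$ for bounded $i$, because the states at their ends are within $C\eta$. Hence the semi-static curve has defect at most $C\eta$ on the two intervals used in Lemma \ref{model}(d), around any time $s_0$ of the loop. Comparing with the curves of that lemma, we obtain
$$
|v(s_0,x+y)-v(s_0,x)-P\cdot y|\le C_0|y|^2+\epsilon^2\qquad(|y|\le3),
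$$
with $\epsilon=C\sqrt\eta$. The same holds at $(x',P')$. Let $\ell=|x-x'|+\epsilon$. If $\ell\le1$, compute $v(s_0,x+y)-v(s_0,x)$ from both expansions, with $|y|=\ell$. This gives $(P-P')\cdot y\le(6C_0+3)\ell^2$. If $\ell>1$, the estimate follows from tameness.
\end{proof}

\begin{lemma}\label{few}
With probability at least $1-C\mu$ the following holds for every $\lambda\in\Lambda$: among any $240$ loops, two are close.
\end{lemma}

\begin{proof}
Suppose that this fails for some $\lambda$. There are $20$ strips, so one of them contains $12$ loops, no two of which are close. By Lemma \ref{obs}(b), a loop of duration $n$ spends a time at least $n/C$ in the region $|u/c-\bar u|\le r_0$. It therefore occupies some cell of scale $\mu$, lying within $\mu$ of this region, for a time at least $n\mu^3/C$. We assign this cell to the loop.

At most two of the $12$ loops fail to avoid such a cell. Otherwise, by Lemma \ref{obs}(b), two of them would come within $4\mu$ of it at phases in the same interval. By Lemmas \ref{graph} and \ref{obs}(c), their states at a common phase would be within $C\mu$. The same would hold at the beginning of that period, so the loops would be close.

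Applying the fact on graphs with $k=1$, we obtain four loops $\gamma_0,\dots,\gamma_3$, each of which avoids the cells assigned to the other three. Let $j_1,j_2,j_3$ be the cells of $\gamma_1,\gamma_2,\gamma_3$.

Divide $\Lambda$ into $O(\eta^{-2})$ boxes of diameter at most $\eta$. Fix a box and a triple of cells. Let $\mathcal Z$ be the set of $\xi$ for which the situation just described occurs with this triple and with some $\lambda$ in this box. For each $\xi\in\mathcal Z$ choose such data, and let $v(\xi)=-\alpha(\lambda,\xi)$.

Take $\xi,\xi'\in\mathcal Z$ agreeing outside the triple, and mark with primes the data of $\xi'$. Let $\gamma_i$, of duration $n$, be one of the loops chosen for $\xi$. It is closed up to an error $\eta$, so (W1) gives
$$
\mathsf S_{\lambda,\xi}(\gamma_i)+n\alpha\le C\eta,\qquad \mathsf S_{\lambda',\xi'}(\gamma_i)+n\alpha'\ge-C\eta .
$$
By \eqref{lip},
$$
v(\xi')\le v(\xi)+C\eta+\frac1n\big(\mathsf S_{\lambda,\xi'}(\gamma_i)-\mathsf S_{\lambda,\xi}(\gamma_i)\big).
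$$
Lemma \ref{comp}, applied for $i=0,\dots,3$, shows that Lemma \ref{iso} holds with $\epsilon=C\eta$ and $\vartheta=\mu^3/C$. Summing over boxes and triples, the probability of failure is at most
$$
C\eta^{-2}\mu^{-9}\big(\eta\,\mu^{-r-4}\big)^3=C\mu^{\beta-3r-21}=C\mu .\qedhere
$$
\end{proof}

\subsection{The coarse scale}

By Lemma \ref{model}(b) and (c), a semi-static curve is outside $\Sigma$ during at most $k_0$ of its periods, where $k_0$ depends only on $\bar Q$, $M$ and $\Lambda$. Set
$$
\ell=24\beta+9,\qquad \ell'=239^2(2k_0+1)(\ell+1),\qquad \varsigma=\frac T{20\,\ell'} .
$$
These numbers do not depend on $\mu_0$ or $\mu$. The next lemma determines how small $\mu_0$ must be.

\begin{lemma}\label{private}
If $\mu_0$ is small, the following holds for all $\lambda$ and $\xi$. Let $\gamma$ be a tame orbit on $[0,1]$ with $\gamma(0)\in B$. Consider at most $\ell k_0$ other tame orbits on $[0,1]$, whose initial points are at distance at least $\varsigma$ from $\gamma(0)$, with $q$ taken modulo $2\pi$. Then the trace of $\gamma$ has a point with $\dist(u/c,\mathcal O)\ge2r_0$ which is at distance at least $5\mu_0$ from the traces of the others.
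\end{lemma}

\begin{proof}
Otherwise let $\mu_0\to0$ and pass to the limit along a subsequence. We obtain orbits for the force function $U$. By Lemma \ref{obs}(a), the trace of $\gamma$ contains a collision-free compact arc, with phases in the interior of the period, which is covered by the traces of the others. One of these has infinitely many points in common with the arc.

At an accumulation point the two solutions of \eqref{eq} have the same $t\in\T$, the same $u$ and the same $\dot u$. These data determine $(z,w)$ up to sign, and they determine $\tau$. Hence they determine the phase, and the state with $q$ modulo $2\pi$. The two orbits then have the same initial point modulo $2\pi$, a contradiction.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{gen}]
Assume that the conclusion of Lemma \ref{few} holds and that (G) fails for some $\lambda\in\Lambda$. Then $\mathcal N\cap B$ contains $\ell'$ points at mutual distances at least $2\varsigma$. Let $\gamma_i$ be semi-static curves passing through them at time $0$. Each has a backward loop inside $[-C\eta^{-4},0]$ and a forward loop inside $[1,C\eta^{-4}]$.

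\emph{Selection of the curves.} A maximal family of forward loops, no two of which are close, has at most $239$ members. So a proportion at least $1/239$ of the forward loops are close to one of them, which we call the forward reference loop. Keep only the corresponding curves, and repeat the selection with the backward loops. At least $(2k_0+1)(\ell+1)$ curves remain.

For $i\ne i'$, draw an edge from $i$ to $i'$ if one of the periods during which $\gamma_i$ is outside $\Sigma$ begins at distance less than $\varsigma$ from $\gamma_{i'}(0)$, modulo $2\pi$. At most $k_0$ edges leave each vertex. We can therefore keep $\ell+1$ curves $\gamma_0,\dots,\gamma_\ell$ with no edges among them.

By Lemma \ref{private}, for each $i$ there is a cell $j_i$ of scale $\mu_0$ which $\gamma_i|_{[0,1]}$ occupies for a time at least $1/C$, and which the other curves avoid in the periods when they leave $\Sigma$. By Lemma \ref{obs}(a), all tame orbits avoid $j_i$ while they are in $\Sigma$. Thus $j_i$ is avoided by the other curves at all times, and by both reference loops.

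\emph{Almost optimal paths.} Let $x^-$ be the initial point of the backward reference loop and $x^+$ the final point of the forward one. There are integers $n_i^-\le0<n_i^+$, of size at most $C\eta^{-4}$, and integer-time points $y_i^\pm$ of the reference loops with $|y_i^\pm-\gamma_i(n_i^\pm)|\le\sqrt\mu$. Let $\hat\gamma_i$ be the path made of three pieces: the backward reference loop from $x^-$ to $y_i^-$, the curve $\gamma_i$ on $[n_i^-,n_i^+]$, and the forward reference loop from $y_i^+$ to $x^+$. It has two jumps of size at most $\sqrt\mu$, and its duration is at most $C\eta^{-4}$. Its action is defined as the sum of those of the pieces.

A loop is almost closed and has action at most $C\eta$. So the first piece has action at most $C\eta-\Phi(y_i^-,x^-)$, and the third at most $C\eta-\Phi(x^+,y_i^+)$. The second piece is semi-static, so its action is at most
$$
\Phi(y_i^-,x^-)+\Phi(x^-,x^+)+\Phi(x^+,y_i^+)+C\sqrt\mu .
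$$
Adding up,
\begin{equation}\label{opt}
\text{action of }\hat\gamma_i\ \le\ \Phi(x^-,x^+)+C\sqrt\mu,\qquad i=0,\dots,\ell .
\end{equation}

\emph{Probability of this situation.} Divide the range of $(\lambda,\alpha)\in\R^3$ into boxes of size $\sqrt\mu\,\eta^4$, and the range of $(x^-,x^+)\in X^2$ into boxes of size $\sqrt\mu$. There are at most $C\mu^{-7/2}\eta^{-12}$ pairs of boxes, and at most $C$ choices of the cells $j_1,\dots,j_\ell$. Fix the boxes and the cells, and let $\mathcal Z$ be the set of $\xi$ for which the situation occurs with them. For each $\xi\in\mathcal Z$ choose such data, and let $v(\xi)=\Phi(x^-,x^+)$.

Take $\xi,\xi'\in\mathcal Z$ agreeing outside the cells, and let $\hat\gamma_i$ be one of the paths chosen for $\xi$. By the triangle inequality and the Lipschitz continuity of $\Phi$, its action in the system $(\lambda',\xi')$ is at least $v(\xi')-C\sqrt\mu$. Passing from $(\lambda',\alpha')$ to $(\lambda,\alpha)$ changes this action by at most $C\sqrt\mu$, by \eqref{lip} and the bound on the duration. Together with \eqref{opt} this gives
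$$
v(\xi')\le v(\xi)+C\sqrt\mu+\mathsf S_{\lambda,\xi'}(\hat\gamma_i)-\mathsf S_{\lambda,\xi}(\hat\gamma_i).
$$
Lemma \ref{comp}, applied to the pieces of $\hat\gamma_0,\dots,\hat\gamma_\ell$, shows that Lemma \ref{iso} holds with $\epsilon=C\sqrt\mu$ and $\vartheta=1/C$. Since $\mu_0$ is fixed, the total probability is at most
$$
C\mu^{-7/2}\eta^{-12}\mu^{\ell/2}=C\mu^{(\ell-7)/2-12\beta}=C\mu .
$$
Adding the probability from Lemma \ref{few}, we see that (G) fails somewhere in $\Lambda$ with probability at most $C\mu$. For small $\mu$ some choice of $\xi$ therefore gives (G) on all of $\Lambda$. Since $r$ is arbitrary and $\mu_0$ is as small as we wish, density is proved.
\end{proof}

\section{Miscellaneous remarks}

\subsection{Solutions without collisions}

The set $\{z=0\}$ has codimension two in $\{\mathcal K=0\}$, so the orbits that meet it form a set of measure zero. By continuous dependence, any finite part of one of our solutions is approximated by a non-empty open set of classical solutions. In particular, the drift between any two values in an interval of instability is realized, up to the small relative error allowed in the definition, by an open set of motions without collisions. We do not claim that the collapsing or periodic solutions are free of collisions.

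\subsection{The spatial problem}

Consider force functions on $\T\times\R^3$ that are even in $u_3$. The plane $u_3=0$ is invariant. Restriction to it is a continuous linear surjection between Fr\'echet spaces, hence an open map, and the preimage of a residual set is residual. Theorems \ref{A} and \ref{B} thus hold for generic spatial perturbations with this plane of symmetry. Without the symmetry the problem remains open.

\subsection{What is not proved}

The intervals in Theorem \ref{A} are produced by the behaviour of a generic $U$ far from the centre, and we cannot prescribe their location. When $\bar f\ne0$ is small, Theorem \ref{C} still gives intervals close to the centre, but they stop at $a$ of order $|\bar f|+\ve^2$. As $a\to0$ the averaged force function is then dominated by a linear function on the sphere of orbits, which has no saddle. Whether collapse is generic in this case is not decided here.

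Finally, the proof gives no estimate of the drifting time, and it does not exhibit an explicit force function. In particular it does not apply to a given analytic model such as the elliptic restricted three-body problem.

\end{document}
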